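# Every k-connected graph has Ω(k/log Δ) disjoint connected dominating sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every k-connected graph of maximum degree Δ contains Ω(k/log Δ) pairwise disjoint connected dominating sets, and that this is optimal up to a constant factor. The best previous bound for n-vertex graphs was Ω(k/log² n), and it was open whether Ω(k/log n) holds. We also find Ω(k/log n) such sets in randomized polynomial time. Consequences include a Győri–Lovász theorem with highly connected parts and the Itai–Zehavi conjecture within a factor O(log Δ). Lovász's path-removal conjecture and Thomassen's partition conjecture follow for graphs whose maximum degree is at most a suitable exponential in their connectivity.

## 1. Introduction

The Győri–Lovász theorem says that a k-connected graph can be partitioned into k connected parts with prescribed sizes and terminals. Casel, Friedrich, Issac, Niklanovits and Zeif [1] gave an efficient construction for chordal graphs. Hajiaghayi, JafariRaviz, Kaviani and Mohammadkhani [2] recently gave a polynomial-time construction for all graphs.

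In these results the parts are merely connected, and in general the partition must be rebuilt when the sizes change. The stronger structural question is whether vertex connectivity itself can be divided into disjoint pieces.

A *connected dominating set* (CDS) is a vertex set that induces a connected subgraph and contains a neighbour of every vertex outside it. Every superset of a CDS is a CDS. So disjoint CDSs give a connected partition however the remaining vertices are distributed. They are the vertex analogue of the edge-disjoint spanning trees of Tutte and Nash-Williams. Niklanovits, Simonov, Verma and Zeif [3] used them to construct Győri–Lovász partitions.

**Previous results.** Let G be k-connected with n vertices.

- Censor-Hillel, Ghaffari and Kuhn [4] found Ω(k/log⁵ n) disjoint CDSs and a *fractional* packing of value Ω(k/log n). They also gave graphs with only O(1 + k/log n) disjoint CDSs.
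- Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [5] improved the integral bound to Ω(k/log² n). To our knowledge this is the best previous general bound.
- Draganić and Krivelevich [6] obtained (1−o(1))d/log d disjoint CDSs in pseudorandom d-regular graphs. They asked whether Ω(k/log n) holds for all k-connected graphs.

We answer this question and remove the dependence on n. Logarithms are natural.

**Theorem 1.** There is an absolute constant c > 0 such that every k-connected graph of maximum degree at most Δ, where Δ ≥ 2, contains ⌊ck/log Δ⌋ pairwise disjoint connected dominating sets. Moreover, ⌊ck/log n⌋ such sets can be found in randomized polynomial time.

The bound is optimal up to the constant for all large k and all 3k ≤ Δ ≤ 2ᵏ, even for chordal graphs (Section 7). For k-connected k-regular graphs it gives Ω(k/log k) sets, however many vertices there are.

In the following corollaries, C and c′ are positive absolute constants, and G is k-connected with n vertices and maximum degree at most Δ.

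**Corollary 2 (Győri–Lovász with highly connected parts).** Let ℓ, t ≥ 1 be integers and let 0 < γ ≤ 1. Let X₁,…,X_t be disjoint vertex sets of total size x, and suppose k ≥ C(x + tℓ/γ) log Δ. Then there are disjoint sets Bᵢ ⊇ Xᵢ with |Bᵢ∖Xᵢ| ≤ γn/t such that:

- every superset of Bᵢ induces an ℓ-connected subgraph;
- every vertex has at least ℓ neighbours in every Bᵢ.

In particular, for all integers nᵢ ≥ |Xᵢ| + γn/t with sum n, there is a partition into ℓ-connected parts Vᵢ ⊇ Xᵢ with |Vᵢ| = nᵢ.

Spanning trees with a common root are *independent* if, for each vertex, its paths to the root are internally disjoint. Itai and Zehavi [7] conjectured that k-connected graphs have k such trees. This is known for k ≤ 4, and the best general bound was Ω(k/log² n); see [6].

**Corollary 3.** For every root, G has ⌊c′k/log Δ⌋ independent spanning trees.

**Corollary 4.** Suppose k ≥ Cℓ log Δ.

1. Any two vertices are joined by a path P such that G − V(P) is ℓ-connected.
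2. For every set X of ℓ vertices, V(G) has a partition into ℓ-connected parts A ⊇ X and B such that every vertex of A has at least ℓ neighbours in B.

Lovász and Thomassen, respectively, conjectured these two conclusions with k depending only on ℓ; see [8]. We do not settle these conjectures for unrestricted degrees, nor the exact Itai–Zehavi conjecture. We claim a polynomial-time algorithm only with log n in place of log Δ.

**Method and credit.** The main step, Theorem 7, expresses the connectivity of a random subhypergraph by events suitable for the Lovász Local Lemma. We use it first to set aside dominating sets while retaining connectivity Ω(k). We use it again to connect those sets fractionally, and then round by matroid intersection.

Several ingredients have earlier sources:

- The use of element connectivity follows Cheriyan and Salavatipour [9].
- The avoiding family in Section 5 is in the spirit of Chuzhoy and Khanna [10].
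- The density argument in Section 3.1 is of Mader's type.
- Counting cuts by random contraction goes back to Karger. Our count is closely related to the work on minimal cutsets by Easo, Severo and Tassion [11], and especially to the contraction exploration of Hartarsky, Severo and Teixeira [12]. We prove the version we need.

## 2. Tools

Throughout, put

$$\varepsilon=10^{-10},\qquad L=\Delta^{12},\qquad \eta=\Delta^{-14}.$$

Our hypotheses will always imply Δ ≥ k ≥ C log Δ for a large constant C, so Δ may be assumed large.

A *cut* is a partition into two nonempty sides. A hypergraph is *k-edge-connected* if every cut is crossed by at least k hyperedges. Parallel hyperedges are allowed, and here k may be real. In a multigraph, δ(X) is the set of edges leaving X. It is a *bond* if both sides induce connected subgraphs.

We use Harris's inequality and two Chernoff bounds for a sum of independent indicators:

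- If the mean is at least μ, the sum is below μ/2 with probability at most $e^{-\mu/8}$.
- If the mean is at most μ, the sum is at least t with probability at most $(e\mu/t)^t$.

Consider independent variables and a finite family of *bad events*, where each event B is determined by a specified nonempty set vbl(B) of variables. The *load* at a variable v is

$$\sum_{B:\ v\in \mathrm{vbl}(B)}\Pr(B)\,e^{\eta|\mathrm{vbl}(B)|}.$$

**Lemma 5.** If every load is at most η/2, then with positive probability no bad event occurs.

*Proof.* Put $x_B=\Pr(B)e^{\eta|\mathrm{vbl}(B)|}\le 1/2$. The product of $1-x_{B'}$ over the events B′ sharing a variable with B is at least $\exp(-2\sum x_{B'})\ge e^{-\eta|\mathrm{vbl}(B)|}$. So the asymmetric Local Lemma applies. ∎

When the variables are indexed by the vertices of G, a *neighbourhood event* at x is an event determined by the variables in N(x). We will use the following observation.

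> **(N)** If each vertex has at most Δ⁴ neighbourhood events, each of probability at most Δ⁻²⁵, then their total load at any variable is at most Δ⁻¹⁹.

The next lemma is standard; compare [9, 13].

**Lemma 6.** Keep each hyperedge of a d-edge-connected hypergraph on ν nodes independently with probability ρ, where d ≥ 1. The result is disconnected with probability at most $2\nu e^{-\rho d/4}$.

*Proof.* The sample stochastically contains the union of ⌊ρd⌋ independent samples of rate 1/d. If there are N ≥ 2 components before one of these rounds, each merges with another with probability at least 1/2. So the expectation of N−1 falls by a factor of at least 3/4 per round. The failure probability is at most $\nu(3/4)^{\lfloor\rho d\rfloor}\le 2\nu e^{-\rho d/4}$. ∎

We also use the usual thinning observation; compare [5].

> **(T)** Suppose a random hypergraph has, with probability θ, a cut crossed by fewer than t hyperedges. After each hyperedge is kept independently with probability 1/2, it is disconnected with probability at least 2⁻ᵗθ.

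Besides the Tutte–Nash-Williams theorem and Edmonds' matroid union and intersection theorems, we cite two results.

**Reduction theorem** (Hind–Oellermann [14]; Chekuri–Korula [15]). Consider a graph with a set of terminals. Suppose every two terminals are joined by k paths that share no edge and no non-terminal. For every edge between two non-terminals, either deleting it or contracting it preserves this property.

**Matroid rounding theorem** (Király–Lau–Singh [16]; see also [17]). Let E₁,…,E_r be subsets of the ground set of a matroid, with each element in at most two of them. Suppose a point y of the base polytope satisfies y(E_j) ≤ 1 for all j. Then some base has at most two elements in each E_j, and such a base can be found in polynomial time.

## 3. A local lemma for connectivity

A *system* is a hypergraph with hyperedges of size at most Δ, together with a set of *sites*. We call the vertices of the hypergraph *nodes*. Sites play two roles:

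- Each hyperedge has a site as its *owner*. Distinct hyperedges have distinct owners.
- An incidence (e,x), with x ∈ e, may have a site as its *helper*. A site helps at most one incidence, and never an incidence of the hyperedge it owns.

Each site independently receives one of three states. It is *active* with probability p, *blocked* with probability at most ε, and *neutral* otherwise. A hyperedge *safely crosses* a cut if its owner is not blocked and, on each side, it has an incidence with no blocked helper.

**Theorem 7.** There is an absolute constant C₀ with the following property. Suppose the system is k-edge-connected, k ≤ Δ, p ≤ 1/2 and pk ≥ C₀ log Δ. Put λ = pk/20000. Then there is a family of bad events, of load at most Δ⁻²⁰ at each site, such that if none occurs, every cut is safely crossed by

- at least λ hyperedges with active owners, or
- at least Δ³ hyperedges.

The proof occupies this section. Put d = k/100, and note that p ≥ 1/Δ.

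### 3.1 Decomposition into pieces

For a node set X let

$$w(X)=\sum_e\max(|e\cap X|-1,\,0).$$

For disjoint X and Y, exactly w(X∪Y) − w(X) − w(Y) hyperedges meet both.

If there are at least two nodes, we select a *piece*. It consists of a node set P and some of the traces e∩P of size at least two.

**Small piece.** Suppose some P with 2 ≤ |P| ≤ L satisfies w(P) ≥ d(|P|−1). Choose an inclusion-minimal one. Each trace contributes at least one to w(P), so we can retain at most dL traces while preserving this inequality. Every nonempty proper subset X of P has w(X) ≤ d(|X|−1). Hence the retained hypergraph is d-edge-connected.

**Large piece.** Otherwise,

$$w(X)\le d|X|\qquad\text{whenever }|X|\le L. \tag{1}$$

Choose an inclusion-minimal P with |P| ≥ 2 and $w(P)\ge \frac k2(|P|-\sqrt{|P|})$, and retain all its traces of size at least two. Such a set exists: the full node set qualifies, because every node lies in at least k hyperedges of size at least two.

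By minimality, a cut of P with side sizes x ≤ y is crossed by at least

$$\tfrac k2\left(\sqrt x+\sqrt y-\sqrt{x+y}\right)\ \ge\ \tfrac k4\sqrt x \tag{2}$$

traces.

Now contract P to a single node. For each hyperedge meeting P, keep one of its incidences there, together with that incidence's helper. The result is again a k-edge-connected system. Repeat until one node remains.

A hyperedge shrinks whenever it is used in a piece. So each hyperedge is used in at most Δ pieces, and each site in at most 2Δ pieces.

Given a cut of the original system, consider the first piece whose underlying set of original nodes is split by it. No single node of this piece is split, so we obtain a cut of the piece. A hyperedge that safely crosses this cut also safely crosses the original one.

It therefore suffices to prove the conclusion of Theorem 7 for each piece, with load at most Δ⁻²².

For a piece, form a multigraph Γ by replacing each hyperedge with a path through its nodes. The *sites on an edge* of Γ are the owner of its hyperedge and the helpers, if any, at its two ends. An edge is *dead* if one of its sites is blocked, and *alive* otherwise. Each edge carries at most three sites. Each site lies on at most 2Δ edges, and on at most four edges at any one node.

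### 3.2 Small pieces

We use a single bad event: some cut of the piece is safely crossed by fewer than λ = pd/200 hyperedges with active owners. It depends on at most dL(Δ+1) ≤ 1/η sites.

To estimate its probability, *select* each active site independently with probability 1/2. Put μ = pd/20. By Lemma 6 and (T), the hyperedges with selected owners fail to form a μ-edge-connected hypergraph with probability at most $2^{\mu}\cdot2Le^{-pd/16}$.

Condition on a set of selected sites for which this hypergraph is μ-edge-connected. The corresponding paths form a μ-edge-connected spanning subgraph of Γ. The unselected sites are blocked independently, each with probability at most 2ε ≤ 1/16.

For each helper, and each of the at most two path edges at its incidence, toss an independent coin that is bad with probability 1/4. We can couple the coins with the states so that all coins of a blocked helper are bad. Edges with no bad coin occur independently, each with probability at least 9/16, and those on the selected paths are alive. By Lemma 6 they fail to connect the piece with probability at most $2Le^{-\mu/8}$.

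Apply (T) once more, to the hyperedges with active owners, each restricted to its incidences with no blocked helper. The bad event has probability at most

$$2^{\lambda}\cdot 2L\left(2^{\mu}e^{-pd/16}+e^{-\mu/8}\right)\le 4Le^{-pd/400}.$$

Its load is at most Δ⁻²² if C₀ is large.

### 3.3 Large pieces: cuts with a small side

Let deg(x) be the number of hyperedges of the piece containing x, and let vol(X) be the sum of deg(x) over X. By (2), deg(x) ≥ k/4.

Call two nodes adjacent if they share a hyperedge. It suffices to handle sets X with |X| ≤ L that are connected under this adjacency. Indeed, if X′ is a component of X, a hyperedge meeting X′ has no node in X∖X′.

By (1), the hyperedges with at least two nodes in X contribute at most 2w(X) ≤ vol(X)/2 to vol(X). So at least vol(X)/2 hyperedges have exactly one node in X. For each of them, choose one of its nodes outside X. Form the set consisting of its owner and the helpers at these two nodes.

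Each of these sets meets at most three others. Fix at least vol(X)/8 pairwise disjoint ones. Independently, each has an active owner and no blocked helper with probability at least p/2.

Let B_X be the bad event that this happens for fewer than p·vol(X)/32 of them. This threshold is at least pk/128 ≥ λ. By Chernoff,

$$\Pr(B_X)e^{\eta|\mathrm{vbl}(B_X)|}\le e^{-(p/128-3\eta)\mathrm{vol}(X)}\le\prod_{x\in X}z(x),\qquad z(x)=e^{-p\deg(x)/200}.$$

To sum these weights, define f₀(x) = 0 and

$$f_{h+1}(x)=z(x)\prod_{y\sim x}\bigl(1+f_h(y)\bigr).$$

By considering rooted spanning trees, f_h(x) bounds the total weight of the connected sets that contain x and have at most h nodes. The node x has at most Δ·deg(x) neighbours. So if f_h ≤ Δ⁻³⁰ everywhere, then

$$f_{h+1}(x)\le \exp\!\left(-\deg(x)\left(p/200-\Delta^{-29}\right)\right)\le e^{-pk/1600}\le\Delta^{-30}.$$

By induction, this bound holds for all h.

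A given site can belong to vbl(B_X) only if X contains one of at most 2Δ specified nodes. So the events B_X have load at most 2Δ⁻²⁹.

### 3.4 Large pieces: cuts with two large sides

From now on we work in Γ. Write r(x) ≥ k/4 for the degree of x in Γ. By (2), every cut satisfies

$$|\delta(X)|\ge\sqrt{\min(|X|,\,|P\setminus X|)}. \tag{3}$$

We also have the following property.

> **(★)** If a spanning subgraph of Γ retains at least one sixth of the edges at every node, then all its components have more than L nodes.

Indeed, a component X has at least k|X|/48 edges. If |X| ≤ L, then Γ[X] has at most w(X) ≤ k|X|/100 edges, a contradiction.

**Node events.** For each node x, declare it bad that more than r(x)/3 of its edges are dead. This requires at least r(x)/12 blocked sites among at most 3r(x). Its probability is therefore at most $(36e\varepsilon)^{r(x)/12}\le e^{-r(x)/12}$. These events have load at most $2\Delta e^{-k/100}$.

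**Witness events.** Place a private *token* on each edge. An *item* is a site or a token, so each edge carries at most four items. A *witness* is a set Y of items such that:

1. Y is an inclusion-minimal set meeting every edge of some bond whose sides both have more than L nodes;
2. at every node, at least one third of the edges carry no item of Y;
3. Y contains at most Δ⁴ tokens.

For each witness, declare it bad that all its sites are blocked. By (3), a witness has size s ≥ √L/(2Δ) = Δ⁵/2. So at least s/2 of its items are sites.

**Claim A.** If no node event or witness event occurs, every cut with both sides larger than L has more than Δ⁴ alive edges.

*Proof.* Suppose such a cut has at most Δ⁴ alive edges. While some node has more alive edges across the cut than to its own side, move it across. Each move reduces the number of alive edges in the cut. So there are at most Δ⁴ < L moves, and both sides stay nonempty.

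Let F be the set of alive edges in the final cut. Let Γ′ be the spanning subgraph formed by the alive edges outside F. It is disconnected, and it retains at least one third of the edges at every node. By (★), all its components are larger than L.

Contract these components in the connected graph Γ and choose a bond of the quotient. This gives a bond of Γ with both sides larger than L, all of whose edges are dead or in F.

The blocked sites, together with the tokens of F, meet every edge of this bond. A minimal subset that does so avoids all edges of Γ′, so it is a witness. Its bad event occurs, a contradiction. ∎

Each hyperedge supplies fewer than Δ edges. Thus Claim A gives the required Δ³ safely crossing hyperedges.

**Claim B.** At most 26400ˢ witnesses of size s contain a given site.

*Proof.* Consider the following auxiliary experiment.

*Stage 1.* Mark each item independently with probability 1/600. An edge is *unmarked* if it carries no marked item. A node is *poor* if fewer than one sixth of its edges are unmarked. Keep all unmarked edges and all edges at poor nodes. The resulting components are the initial *clusters*. By (★), each has more than L nodes.

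*Stage 2.* While there are at least two clusters, take a smallest cluster Q. Choose a uniformly random edge of δ(Q), and merge the two clusters that it joins.

Fix a witness Y of size s and a corresponding bond δ(X). Then |δ(X)| ≤ 2Δs. We show that, with probability at least 3300⁻ˢ, one side of this bond occurs as a cluster.

With probability 600⁻ˢ, all of Y is marked. Condition on this. By property 2, a node x can be poor only if at least r(x)/24 items are marked among at most 4r(x) items outside Y. This has probability at most

$$(96e/600)^{r(x)/24}\le2^{-k/96}.$$

By Harris's inequality, no endpoint of an edge in δ(X) is poor with probability at least $(1-2^{-k/96})^{4\Delta s}\ge2^{-s}$. In that case, Stage 1 keeps no edge of δ(X).

Now suppose that no edge of δ(X) has been used and neither side is yet a cluster. The selected cluster Q is a proper subset of one side. Put b = |δ(Q)| and a = |δ(Q)∩δ(X)|. That side is connected, so a ≤ b−1. By (3), b ≥ √|Q|. The probability of avoiding δ(X) in this step is

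$$1-\frac ab\ \ge\ b^{-a/(b-1)}\ \ge\ e^{-a/\sqrt b}\ \ge\ e^{-a|Q|^{-1/4}}.$$

The first inequality is the concavity of log(1−a/b) for a ∈ [0,b−1]. The second uses log b ≤ (b−1)/√b.

Whenever the cluster containing a node is selected, its size at least doubles. Along every run that avoids δ(X), we therefore have

$$\sum a|Q|^{-1/4}\le 2|\delta(X)|\sum_{j\ge0}(2^jL)^{-1/4}\le 26\Delta s\cdot\Delta^{-3}\le s.$$

So, with probability at least e⁻ˢ, Stage 2 avoids δ(X) until one side becomes a cluster. The overall probability is at least (1200e)⁻ˢ ≥ 3300⁻ˢ, as asserted.

Now fix a site v. If v ∈ Y, minimality implies that v lies on an edge of the bond. So a cluster forming a side of such a bond contains one of at most 4Δ specified nodes. In any one run, the clusters containing a given node form a chain. By (3), at most 2(2Δs)² members of this chain define a cut with at most 2Δs edges.

Each run therefore produces at most 32Δ³s² ≤ 2ˢ of the bonds under consideration. Each of these bonds is produced with probability at least 3300⁻ˢ. Hence there are at most 6600ˢ of them.

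Finally, each bond has at most 4ˢ minimal meeting sets of size s. To generate them, repeatedly take the first edge not yet met and choose one of its at most four items. ∎

By Claim B, the witness events have load at most

$$\sum_{s\ge\Delta^5/2}\left(26400\,\varepsilon^{1/2}e^{\eta}\right)^s\le\sum_{s\ge\Delta^5/2}2^{-s}.$$

The three families of events for a large piece thus have total load at most Δ⁻²². This proves Theorem 7. ∎

## 4. From graphs to systems

From now on G = (V,E) is k-connected with maximum degree at most Δ.

**Lemma 8.** Let D be a dominating set and let R ⊆ V∖D. Suppose D lies in one component of G[D ∪ (R∖Z)] for every Z ⊆ R with |Z| < κ. Then there is a κ-edge-connected system whose nodes are the components of G[D] and whose sites are the vertices of R, such that:

1. each u ∈ R owns a hyperedge e_u, which contains a node a(u) whose incidence has no helper;
2. if (e_u,x) has no helper, then u is adjacent to the component x;
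3. if (e_u,x) has helper v, then v is adjacent to both u and x.

The system can be computed in polynomial time.

*Proof.* In G[D∪R], contract each component of G[D] to a terminal. The terminals are pairwise nonadjacent. By Menger's theorem, the reduction theorem applies with ⌈κ⌉ paths. Apply it until no two non-terminals are adjacent, testing each step by maximum flows.

The remaining non-terminals correspond to disjoint connected subsets of R. For every cut of the terminals, at least κ of these subsets are adjacent to both sides. Choose a rooted spanning tree in each subset.

For each v ∈ R, choose a node a(v) adjacent to v, which is possible because D dominates. Let e_u consist of all nodes adjacent to u, together with the nodes a(v) for the children v of u. If x ∈ e_u is not adjacent to u, choose one child v with a(v) = x as the helper. Then |e_u| ≤ Δ, and we have a system with properties 1–3.

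Suppose one of the subsets is adjacent to both sides of a cut. If one of its vertices u is adjacent to both sides, then e_u crosses the cut. Otherwise each of its vertices is adjacent to exactly one side. Then some parent u and its child are adjacent to different sides, and again e_u crosses the cut. Distinct subsets give distinct hyperedges. ∎

## 5. Setting aside a dominating set

An arbitrary dominating set may contain a separator of G. The next proposition finds a set that dominates every vertex many times and whose removal preserves linear connectivity.

**Proposition 9.** Put κ = εk/8. If k ≥ C log Δ for a sufficiently large absolute constant C, there is a partition V = S ∪ R such that:

1. every vertex has at least κ neighbours in S;
2. R∖Z is a CDS of G for every set Z with |Z| < κ.

*Proof.* We first construct a small family of dominating sets such that every small vertex set is avoided by one of them.

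Let t = ⌈log Δ⌉ and g = ⌊k/(100t)⌋, so that tg ≥ k/200. Take 4tg labels, and divide the first half into g groups of size 2t. Let 𝒥 be the family of all t-element subsets of the groups. Then |𝒥| ≤ g4ᵗ ≤ Δ³. Any set of at most tg labels has at most t labels in some group, so it is disjoint from a member of 𝒥.

Give each vertex an independent uniform label. Let D_J be the set of vertices with label in J. Let W be the set of vertices with label in the second half.

A given vertex has no neighbour in a given D_J with probability at most $e^{-k/(4g)}\le\Delta^{-25}$. It has fewer than k/4 neighbours in W with probability at most $e^{-k/16}$. By (N) and Lemma 5, we can fix labels for which none of these events occurs.

For each J ∈ 𝒥, apply Lemma 8 to D_J and V∖D_J, obtaining a k-edge-connected system. Give the vertices fresh independent states: active with probability 1/2, blocked with probability ε, and neutral otherwise. Use the same states in all the systems.

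Their bad events from Theorem 7 have total load at most Δ⁻¹⁷. Add, for each vertex, the event that it has fewer than κ blocked neighbours in W. This has probability at most $e^{-\varepsilon k/32}$. By (N) and Lemma 5, some outcome avoids all these events.

Let S be the set of blocked vertices in W, and let R = V∖S. Property 1 holds.

For property 2, let |Z| < κ. Choose J ∈ 𝒥 avoiding the labels of Z. Then D_J ⊆ R∖Z.

Every cut of the system for J is safely crossed by at least k/40000 hyperedges. At most 2|Z| < k/40000 hyperedges have an owner or helper in Z. So each cut is crossed by a path whose internal vertices are unblocked and outside Z.

It follows that D_J lies in one component of G[R∖Z]. Since D_J dominates G, the set R∖Z is a CDS. ∎

## 6. Proof of Theorem 1

We need one rounding lemma.

**Lemma 10.** Let M₁,…,M_m be disjoint multigraphs with nonnegative edge weights, in which every cut has weight at least 1. Suppose each edge *uses* at most two resources, and the edges using any one resource have total weight at most 1/16. Then one can find, in polynomial time, a spanning tree of each Mᵢ such that no resource is used twice in total.

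*Proof.* Take the direct sum of the graphic matroids. By the Tutte–Nash-Williams theorem, twice the weight vector dominates a point y of its base polytope. The edges using any one resource have total y-value at most 1/8.

Replace every edge by eight parallel copies, each with the same resources and the same y-value. Let 𝓜_j be the j-fold union of the resulting matroid. The new vector lies in the base polytope of 𝓜₈, and it puts total value at most 1 on each resource. The matroid rounding theorem gives eight disjoint bases that together use each resource at most twice.

Join two of their elements if they share a resource. This conflict graph has maximum degree at most two, so it is the union of three matchings.

Suppose we have 2j disjoint bases and one matching. The vector equal to 1/2 on the union of the bases lies in the base polytope of 𝓜_j. It also lies in the independent-set polytope of the partition matroid that allows at most one element of each matched pair. By Edmonds' matroid intersection theorem, the union contains j disjoint bases that together contain no matched pair.

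Apply this to the three matchings, with j = 4, 2, 1. The final base has no conflicts. ∎

*Proof of Theorem 1.* Let C₁ be a sufficiently large absolute constant, and put

$$\kappa=\frac{\varepsilon k}{8},\qquad p=\frac{C_1\log\Delta}{\kappa},\qquad m=\left\lfloor\frac{\varepsilon}{p}\right\rfloor,\qquad \lambda=\frac{p\kappa}{20000}.$$

Then m = ⌊ck/log Δ⌋ with c = ε²/(8C₁). We may assume m ≥ 1. Then p ≤ ε, and Proposition 9 gives a partition V = S ∪ R.

**Step 1: dominating sets.** Partition S uniformly at random into D₁,…,D_m. A given vertex has no neighbour in a given Dᵢ with probability at most $e^{-\kappa/m}\le\Delta^{-C_1}$. By (N) and Lemma 5, we can fix a partition in which every Dᵢ dominates G.

By property 2 of Proposition 9, Lemma 8 applies to Dᵢ and R. Let Hᵢ be the resulting κ-edge-connected system. If v is a helper in Hᵢ, write πᵢ(v) for the owner of the hyperedge it helps. This owner is a neighbour of v.

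**Step 2: a partial colouring of R.** Independently, give each vertex of R colour i with probability p, for each i ≤ m. Otherwise leave it uncoloured. In Hᵢ, regard a site as active if it has colour i, and as blocked if it has another colour. The blocking probability is at most mp ≤ ε.

Take the bad events of Theorem 7 for all the Hᵢ. Their total load is at most mΔ⁻²⁰ ≤ Δ⁻¹⁹. For each v ∈ R, add the bad event

$$\#\{i:\ \pi_i(v)\text{ is defined and has colour }i\}\ \ge\ \lambda/32. \tag{4}$$

Grouping the indices by the vertex πᵢ(v) writes the left side as a sum of independent indicators with mean at most mp ≤ ε. So (4) is a neighbourhood event of probability at most $e^{-\lambda/32}\le\Delta^{-25}$. By (N) and Lemma 5, we can fix a colouring that avoids all these events.

**Step 3: assigning the uncoloured vertices.** Define a multigraph Mᵢ on the nodes of Hᵢ as follows. For each owner u that is not blocked in Hᵢ, join a(u) to each other node of e_u whose incidence has no blocked helper. This edge represents a path in G through u and possibly one helper. Its resources are the uncoloured vertices among these at most two vertices.

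Give the edge weight 1/λ if u has colour i, and weight Δ⁻³ otherwise. Note that 1/λ ≥ Δ⁻³.

A hyperedge that safely crosses a cut supplies an edge of Mᵢ across that cut. So, in either case of Theorem 7, every cut of Mᵢ has weight at least 1.

Consider an uncoloured vertex v. In each Mᵢ, it is the owner for at most Δ edges, all of weight Δ⁻³. It is the helper for at most one edge, which receives weight 1/λ only if πᵢ(v) has colour i. Since (4) does not occur, the total weight of the edges using v is at most

$$\frac1{32}+m(\Delta+1)\Delta^{-3}\le\frac1{16}.$$

Apply Lemma 10. Let Aᵢ consist of Dᵢ, the vertices of colour i, and the resources used by the spanning tree of Mᵢ. The sets Aᵢ are pairwise disjoint. The spanning tree joins all components of G[Dᵢ] inside G[Aᵢ]. Since Dᵢ dominates G, each Aᵢ is a CDS.

**The algorithm.** Take Δ = n. The proof has four random stages: two in Proposition 9, and Steps 1 and 2. In each stage, the sum of the probabilities of all bad events is at most the sum of the loads, which is at most nη/2 ≤ n⁻¹³. So plain independent sampling succeeds with high probability.

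The pieces and the bad events appear only in the analysis and need not be computed. The other operations are polynomially many applications of Lemma 8 and one application of Lemma 10. ∎

## 7. Sharpness and corollaries

**Sharpness.** We use a set-cover construction in the spirit of [4]. Let k be large and let 3k ≤ Δ ≤ 2ᵏ. Take a clique Q on 2k vertices. Add Δ−2k ≥ Δ/3 new vertices, each joined to an independent uniformly random k-subset of Q. The graph is chordal and k-connected, and its maximum degree is at most Δ.

Put t = ⌊(log Δ)/10⌋ ≤ k/2. A new vertex has no neighbour in a fixed t-subset of Q with probability at least $4^{-t}\ge\Delta^{-0.14}$. Since

$$(2k)^t\exp(-\Delta^{0.86}/3)<1,$$

there is an outcome in which no t-subset of Q dominates all the new vertices.

Every CDS contains a neighbour of each new vertex, so it contains more than t vertices of Q. Hence there are at most 2k/(t+1) ≤ 20k/log Δ disjoint CDSs.

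*Proof of Corollary 2.* Let M = ⌈t(ℓ+1)/γ⌉. For large C, Theorem 1 gives x+2M disjoint CDSs. At least 2M of them avoid all the Xᵢ, and at least M of those have size at most n/M. Form Bᵢ from Xᵢ and ℓ+1 of these small CDSs, using different ones for different i. Then |Bᵢ∖Xᵢ| ≤ γn/t.

A superset of Bᵢ has more than ℓ vertices. Deleting fewer than ℓ of them leaves one of the CDSs intact, so what remains is connected. Every vertex lies in at most one of the ℓ+1 CDSs and has a neighbour in each of the others. The prescribed sizes are obtained by distributing the remaining vertices arbitrarily. ∎

*Proof of Corollary 3.* This implication is standard; see [6]. Discard the CDS containing the root, if there is one. Take a spanning tree of each remaining CDS, and attach every other vertex of G to it as a leaf. The internal vertices of any path in the resulting tree lie in its CDS, so the trees are independent. ∎

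*Proof of Corollary 4.* Apply Corollary 2 with t = 2, γ = 1 and X₂ = ∅, enlarging C if necessary. For part 1, let X₁ consist of the two given vertices, and join them by a path in G[B₁]. The complement of this path contains B₂, so it is ℓ-connected. For part 2, take X₁ = X, A = B₁ and B = V∖B₁. ∎
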